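\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tw}{tw}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}

\title{A uniform gap for stable commutator length in Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

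\begin{abstract}
We prove that there is a constant $\varepsilon>0$, independent of the genus, such that every non-trivial element of the Torelli group of a closed surface has stable commutator length at least $\varepsilon$. The same bound holds in the level $3$ congruence subgroup of the mapping class group, for all elements other than multitwists.

The bound comes from counting quasimorphisms, defined using walls in the set of maximal geodesic laminations. The walls are built with two tools: an estimate for intersection numbers under mapping classes that are $3$--adically close to the identity, and the existence of horseshoes of universally bounded period.
\end{abstract}

\section{Introduction}

This paper concerns quasimorphisms on Torelli groups whose defect, and whose value on a prescribed element, can be controlled without reference to the genus. By Bavard Duality, such quasimorphisms give lower bounds for stable commutator length ($\scl$) that hold for all surfaces at once.

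Fern\'os, Forester and Tao \cite{FFT} proved that $\scl\geq 1/24$ on the non-trivial elements of every right-angled Artin group. As they point out, positivity was already available from mapping class groups. Finitely generated right-angled Artin groups embed in Torelli groups \cite{Kob}, and each Torelli group has a gap for $\scl$ by a theorem of Bestvina, Bromberg and Fujiwara \cite{BBF2}. However, the bounds in that theorem tend to zero with the genus. We show that the Torelli groups themselves have a uniform gap.

Let $S$ be a closed oriented surface of genus at least $2$. The \emph{Torelli group} $\I(S)$ is the kernel of the action of the mapping class group $\Mod(S)$ on $H_1(S;\Z)$.

\begin{introthm}\label{Thm:Main}
There is a constant $\varepsilon>0$ such that $\scl_{\I(S)}(f)\geq\varepsilon$ for every $S$ and every non-trivial $f\in\I(S)$.
\end{introthm}

Most of the argument takes place in a subgroup of finite index, the kernel $\Mod(S)[3]$ of the action on $H_1(S;\F_3)$. A \emph{multitwist} is a product of powers of Dehn twists about disjoint curves.

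\begin{introthm}\label{Thm:Level}
There is a constant $\varepsilon>0$ such that $\scl_{\Mod(S)[3]}(f)\geq\varepsilon$ for every $S$ and every $f\in\Mod(S)[3]$ that is not a multitwist.
\end{introthm}

Passing to a subgroup can only increase $\scl$. A pure braid group embeds in a Torelli group, by gluing one-holed tori to the boundary components of a planar surface. Hence:

\begin{introcor}
The bound $\scl\geq\varepsilon$ holds for the non-trivial elements of every group that embeds in a Torelli group. This includes all terms of the Johnson filtration, all pure braid groups, and all finitely generated right-angled Artin groups.
\end{introcor}

We have not computed $\varepsilon$, and the value given by the proof is very small. We do not know whether the optimal constant in Theorem~\ref{Thm:Main} is $1/2$.

\subsection*{Related results}

The sharp gap $1/2$ is due to Duncan and Howie for free groups \cite{DH}, and to Heuer for right-angled Artin groups \cite{Heu}. Chen and Heuer recently obtained a uniform gap for $2$--orbifold groups \cite{CH}.

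In mapping class groups, positivity of $\scl$ goes back to work of Endo and Kotschick on Dehn twists \cite{EK}. Calegari and Fujiwara treated pseudo-Anosov elements \cite{CF}, and the general case is in \cite{BBF2}. That paper contains Theorems~\ref{Thm:Main} and~\ref{Thm:Level} with constants depending on $S$. For the full mapping class group this dependence is necessary, since the $\scl$ of a Dehn twist can be arbitrarily small when the genus is large \cite{Kot}.

Farb, Leininger and Margalit \cite{FLM} found a genus-independent lower bound for dilatations in the Torelli group. There is no such bound for translation lengths on the curve graph \cite{BS}, which is one reason that the methods of \cite{CF,BBF2} lose uniformity.

\subsection*{Methods}

The overall plan is that of \cite{FFT}: find walls that never cross their translates, count nested segments of walls, and rule out reversed copies of a segment along the axis of $f$. Non-overlapping counts originate in \cite{EF}, and our walls have thickness, like the curtains of \cite{PSZ}. Here the walls divide the set of maximal geodesic laminations, according to whether a lamination crosses a given rectangle horizontally or vertically.

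For such a wall to avoid crossing its translates, the rectangle should contain a horseshoe for a power of $f$. The main difficulty is to bound this power. Producing fixed points from overlapping rectangles is classical; see \cite{Aou} for recent uses by Aougab, Futer and Taylor. We obtain the overlaps from Proposition~\ref{Prop:Rigid}. It says that unless two curves form a large grid, a mapping class that is $3$--adically close to the identity preserves at least half of their intersection number. Detecting intersections in $p$--covers is an idea found in \cite{Bog,MP}. The point here is that the degrees of the covers do not depend on the number of intersections.

Reversed copies are excluded using the fact that $3$ is odd. An element that reverses a long piece of the axis has an odd power that is close to the identity, and this power still reverses a piece of the axis.

\subsection*{An outline of the paper}

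Section~\ref{Sec:Prelim} contains background and three elementary lemmas on surfaces. In Section~\ref{Sec:Walls} we build quasimorphisms from abstract walls. Section~\ref{Sec:Covers} proves the estimate on intersection numbers, and Section~\ref{Sec:Horseshoe} uses it to find horseshoes. We define the walls in Section~\ref{Sec:Lam} and show in Section~\ref{Sec:Flip} that they cannot be reversed. The proofs are completed in Section~\ref{Sec:Last}.

\section{Preliminaries}\label{Sec:Prelim}

Throughout, $\Pi=\pi_1(S)$ and $G=\Mod(S)[3]$. A constant is \emph{universal} if it depends neither on $S$ nor on the mapping classes involved. Constants in the statements below depend only on the parameters listed before them, and never on $S$. We write $i(\cdot,\cdot)$ for geometric intersection number.

\subsection*{Quasimorphisms and stable commutator length}

The \emph{defect} of a real function $\varphi$ on a group is $\sup|\varphi(uv)-\varphi(u)-\varphi(v)|$, and $\varphi$ is a \emph{quasimorphism} if this is finite. The homogenization $u\mapsto\lim\varphi(u^n)/n$ has at most twice the defect of $\varphi$. If $\varphi$ is homogeneous with defect at most $D$, then $\scl(u)\geq\varphi(u)/2D$. Here $\scl(u)=\infty$ if no positive power of $u$ is a product of commutators. See \cite{Cal}.

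\subsection*{Mapping classes}

Fix a hyperbolic metric on $S$. We identify a geodesic lamination with its preimage in $\HH$. A \emph{lift} of a mapping class is an automorphism of $\Pi$ representing it. Lifts act on $\partial\HH$, and hence on geodesics, preserving crossing and separation. In particular, a mapping class $\psi$ carries the crossing points of two laminations $z,z'$ to those of $\psi z,\psi z'$, preserving their order along leaves. This defines the image under $\psi$ of a leaf segment joining two crossing points.

By Ivanov \cite{Iva}, an element of $G$ either is a multitwist or preserves a connected essential subsurface on which it is pseudo-Anosov.

A connected graph in $S$ \emph{carries} a subgroup of $\Pi$ if the image of its fundamental group contains a conjugate of that subgroup.

\begin{lemma}\label{Lem:Displace}
Let $\Pi'<\Pi$ be finitely generated and not cyclic, and let $u\in G$. A graph carrying $\Pi'$ meets every graph carrying $u(\Pi')$.
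\end{lemma}

\begin{proof}
Otherwise the subsurface filled by $\Pi'$ can be isotoped off its image. It is not an annulus, so there are disjoint essential pairs of pants $P$ and $P'$ with $P'$ isotopic to $uP$. Let $a_i$ and $a_i'$ ($i=1,2,3$) be their corresponding oriented boundary curves.

Suppose some $a_i$ separates. Let $\Sigma,\Sigma'$ be the sides of $a_i,a_i'$ that do not contain $P,P'$ respectively. They carry the same symplectic subspace of $H_1(S;\F_3)$, so they meet, and so do their complements. Thus one contains the other and the difference is an annulus. This annulus contains $P$ or $P'$, which is impossible.

So each $a_i$ is non-separating, and $a_i-a_i'$ is the oriented boundary of a subsurface $\Sigma_i$. This subsurface contains $P$ and not $P'$. The function $\sum_i 1_{\Sigma_i}-1_P+1_{P'}$ does not jump across any of the six curves, so it is constant. But it equals $2$ on $P$ and $1$ on $P'$.
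\end{proof}

\subsection*{Grids}

Let $c,d$ be simple geodesic multicurves. A \emph{$K$--grid} for $(c,d)$ consists of $K$ lifts to $\HH$ of components of $c$ and $K$ lifts of components of $d$, with each of the former crossing each of the latter.

\begin{lemma}\label{Lem:Grid}
In a $K$--grid with $K\geq2$, the segment of each geodesic between its first and last crossing embeds in $S$. In particular, $(c,d)$ has only finitely many $2$--grids modulo $\Pi$.
\end{lemma}

\begin{proof}
Let lifts $\xi,\xi'$ of $c$ cross lifts $\eta,\eta'$ of $d$, and suppose the segment of $\xi$ from $\eta$ to $\eta'$ does not embed. Then some $\gamma\neq1$ stabilizing $\xi$ moves $\eta$ to a lift lying weakly between $\eta$ and $\eta'$, and this lift crosses $\xi'$. If $m-1$ lifts of $c$ separate $\xi$ from $\xi'$, then $\xi'$ is the $m$th lift of $c$ met on leaving $\xi$ along $\eta$, and also along $\gamma\eta$. Hence $\gamma\xi'=\xi'$, which is absurd.
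\end{proof}

\subsection*{Staircases}

Let $z,z'$ be laminations. A \emph{staircase} for $(z,z')$ is a closed curve made of a leaf segment of $z$ and a leaf segment of $z'$, which turns left at one corner and right at the other. Its \emph{handedness} is the direction of the turn from $z$ to $z'$. This is independent of the direction of travel, and it changes when $z$ and $z'$ are interchanged.

Two crossing points of a pair of oriented segments are the corners of a staircase exactly when they have the same sign. So two segments that cross three times contain a staircase. A staircase is \emph{reduced} if it contains no smaller one. The sides of a reduced staircase cross at most once away from the corners, and such a crossing has the opposite sign to the corners.

\begin{lemma}\label{Lem:Hand}
Two staircases for $(z,z')$ of opposite handedness are not freely homotopic.
\end{lemma}

\begin{proof}
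A lift of a staircase follows leaves $\dots,\alpha_i,\beta_i,\alpha_{i+1},\dots$ with $\alpha_i\subset z$ and $\beta_i\subset z'$. Since the turns alternate, $\alpha_i$ separates $\alpha_{i-1}$ from $\alpha_{i+1}$, and similarly for $\beta_i$. So the staircase is essential and all of these leaves cross its axis. Orient every geodesic crossing the axis from the left of the axis to the right. Then $\alpha_i$ and $\alpha_{i+1}$ cross $\beta_i$ with the same sign, which is determined by the handedness.

A leaf $\alpha$ of $z$ crossing the axis lies weakly between some $\alpha_i$ and $\alpha_{i+1}$, so it crosses $\beta_i$ with this sign. A geodesic that crosses the axis, and crosses $\alpha$ with the other sign, must cross $\beta_i$. It is therefore not a leaf of $z'$.
\end{proof}

\section{Walls and counting quasimorphisms}\label{Sec:Walls}

Let a group $\Gamma$ act on a set $\cZ$. A \emph{wall} is a pair $U=(U^-,U^+)$ of disjoint subsets of $\cZ$, and its reverse is $\overline U=(U^+,U^-)$. The two sides need not cover $\cZ$. Two walls are \emph{transverse} if each side of one meets each side of the other.

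Write $U<V$ if $U^+\cup V^-=\cZ$. This implies $V^+\subseteq U^+$ and $U^-\subseteq V^-$. The relation is transitive, and it is reversed by $U\mapsto\overline U$. A \emph{chain} is a sequence $U_1<\dots<U_n$.

Fix a wall $W$, and let $\cW$ be the set of translates of $W$ and $\overline W$. For $x,y\in\cZ$ put $[x,y]=\{U\in\cW: x\in U^-,\ y\in U^+\}$. Fix also $T\in\Gamma$ and $o\in\cZ$, and write $W_j=T^jW$. We assume in this section that:
\begin{enumerate}[label=(W\arabic*)]
\item no two walls of $\cW$ are transverse;
\item $W_0<W_1$, and $o\in W_{-m}^+\cap W_m^-$ for some $m>0$;
\item for all $x,y\in\Gamma o$, the chains in $[x,y]$ have bounded length.
\end{enumerate}

\begin{lemma}\label{Lem:Nest}
Suppose $U_1<U_2$ and $U_3<U_4$, where $U_2,U_3\in[x,y]$. If $U_2^+$ meets $U_3^-$, then $U_1<U_4$.
\end{lemma}

\begin{proof}
Three of the four intersections for $U_2,U_3$ are non-empty, so $U_2^-\cap U_3^+=\emptyset$. A point outside $U_1^+$ lies in $U_2^-$, hence outside $U_3^+$, hence in $U_4^-$.
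\end{proof}

\begin{definition}
An element $u\in\Gamma$ is an \emph{$L$--fold} if $W_i<u\overline W_L<\dots<u\overline W_0<W_j$ for some $i,j$.
\end{definition}

\begin{proposition}\label{Prop:QM}
Let $L\geq0$. If there is no $L$--fold, then $\Gamma$ has a homogeneous quasimorphism of defect at most $18$ whose value on $T$ is at least $1/(L+1)$.
\end{proposition}

\begin{proof}
A \emph{copy} is a translate of the chain $W_0<\dots<W_L$. For $\cA\subseteq\cW$, let $c(\cA)$ be the largest number of copies that can be concatenated to a chain in $\cA$. Put $\omega(\cA)=c(\cA)-c(\overline\cA)$.

Given $x,y,z\in\Gamma o$, let $\cA_x=[x,y]\cap[x,z]$, and define $\cA_y,\cA_z$ similarly. A chain in $[x,z]$ consists of walls of $\cA_x$, then at most one further wall, then walls of $\overline\cA_z$. Conversely, take chains of copies in $\cA_x$ and in $\overline\cA_z$. By Lemma~\ref{Lem:Nest}, applied with the point $y$, they can be concatenated after one copy is dropped from each. Thus
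\[
-2\leq c[x,z]-c(\cA_x)-c(\overline\cA_z)\leq1 .
\]
Exchanging $x$ and $z$ and subtracting gives $|\omega[x,z]-\omega(\cA_x)+\omega(\cA_z)|\leq3$. Summing around the triangle shows that $\varphi(u)=\omega[o,uo]$ has defect at most $9$.

Let $o_n=T^no$. The walls $W_m,\dots,W_{n-m}$ lie in $[o,o_n]$, so $c[o,o_n]\geq n/(L+1)-O(1)$. It remains to bound the number of reversed copies in a chain in $[o,o_n]$, independently of $n$.

Put $r=2m+1$. By (W3), applied to $[o,o_r]$ and its translate $[o_{n-r},o_n]$, all but boundedly many walls of the chain lie in $[o_r,o_{n-r}]$. Suppose three successive reversed copies do. Since $o_r\in W_{m+1}^+$ and $o_{n-r}\in W_{n-m-1}^-$, Lemma~\ref{Lem:Nest} places the middle one between $W_m$ and $W_{n-m}$. This gives an $L$--fold, a contradiction. So the homogenization of $\varphi$ has the stated properties.
\end{proof}

Next we show that a long fold acts like a reflection, and so can be iterated.

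\begin{lemma}\label{Lem:Reflect}
Let $n$ be a positive odd integer. If there is a $300n$--fold, then there are $v\in\Gamma$ and $z\in\cZ$ with $z,v^{2n}z\in W^-$ and $v^nz,v^{3n}z\in W^+$.
\end{lemma}

\begin{proof}
Let $\hgt(z)=\sup\{j:z\in W_j^+\}$. If $\hgt(z)=a$ is finite, then $z\in W_a^+\cap W_{a+2}^-$. Also $\hgt(Tz)=\hgt(z)+1$, so all integer heights occur. For $j\geq1$ let $\delta(j)$ be the greatest length of a chain in $\cW$ from $W_0$ to $W_j$. By (W3), $\delta$ is finite and strictly increasing, and $W_i<W_j$ implies $i<j$.

Let $u$ be an $L$--fold with $L=300n$, and put $V_i=u\overline W_i$. Suppose $a=\hgt(z)$ lies in $[1,L-3]$. Then $uz\in V_{a+2}^+\cap V_a^-$, so $b=\hgt(uz)$ is finite, and Lemma~\ref{Lem:Nest} gives
\[
V_{a+3}<W_{b+3},\qquad W_{b-1}<V_{a-1}.
\]
Let $z',a',b'$ be a second such triple, with $a'\geq a+5$. Then $W_{b'-1}<V_{a'-1}<V_{a+3}<W_{b+3}$, and comparing values of $\delta$ gives $b-b'+4>a'-a-4$. If $b-b'\geq5$ we also have $V_{a'+3}<W_{b'+3}<W_{b-1}<V_{a-1}$, so $a'-a+4>b-b'-4$. This last inequality is trivial when $b-b'<5$. Hence $|(a+b)-(a'+b')|<8$.

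Any two heights in $[1,L-3]$ can be compared with a third. So $\hgt(z)+\hgt(uz)$ is within $16$ of an integer $C$ throughout this range. Let $v=T^{L/2-C}uT^{L/2}$. Then
\[
|\hgt(vz)+\hgt(z)|\leq16\quad\text{whenever}\quad|\hgt(z)|\leq150n-3 .
\]
Choose $z$ of height $-48n-2$. By induction, $\hgt(v^iz)$ is within $16i$ of $(-1)^i\hgt(z)$ for $i\leq3n$, and the conclusion follows.
\end{proof}

\section{Intersection numbers and $3$--covers}\label{Sec:Covers}

A \emph{$3$--cover} of $S$ is a connected cover whose fundamental group contains a normal subgroup of $\Pi$ of index a power of $3$. Equivalently, it is a composition of cyclic covers of degree $3$. An \emph{elevation} of a closed curve is a component of its pullback to a cover.

Let $G_k=G_k(S)$ be the group of mapping classes having a lift $\Phi$ such that $\rho\circ\Phi=\rho$ for every homomorphism $\rho$ from $\Pi$ to a $3$--group of order at most $3^k$. Thus $G_1=G$.

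\begin{lemma}\label{Lem:Deep}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $u\in G$ then $u^{3^k}\in G_k$.
\item Given $n$ and $j$ there is $k$ with the following property. If $\psi\in G_k$, with lift $\Phi$ as above, and $S'$ is a $3$--cover of degree at most $n$, then $\Phi$ preserves $\pi_1(S')$ and its restriction defines an element of $G_j(S')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Filter $\operatorname{Aut}(\Pi)$ by the kernels of its actions on the quotients of $\Pi$ by the lower exponent--$3$ central series. The successive quotients of this filtration have exponent $3$; see the proof of \cite[Theorem~2.4]{Par}. This gives (1).

For (2), let $\rho'$ be a homomorphism from $\pi_1(S')$ to a $3$--group of order at most $3^j$. Its kernel defines a $3$--cover of $S$ of bounded degree. The normal core of this kernel in $\Pi$ has bounded $3$--power index, so it contains every $\gamma^{-1}\Phi(\gamma)$ once $k$ is large.
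\end{proof}

\subsection*{Curves of bounded complexity}

A finite set of free homotopy classes has \emph{complexity at most $L$} if it is represented by edge loops of total combinatorial length at most $L$ in some graph embedded in $S$.

\begin{lemma}\label{Lem:Separate}
Given $L$ there is $k$ such that any two distinct conjugacy classes of joint complexity at most $L$ remain distinct in a $3$--group quotient of $\Pi$ of order at most $3^k$. In particular, if $\psi\in G_k$ and $\{b,\psi b\}$ has complexity at most $L$, then $\psi b=b$.
\end{lemma}

\begin{proof}
Discard the unused edges of the graph, and take a regular neighborhood of what remains. In each complementary component of genus at least $2$, collapse handles until the genus is $1$.

Let $Z$ be the union of the neighborhood and the planar complementary components. Every remaining component has positive genus. So two loops in $Z$ are homotopic in the surface exactly when they are homotopic in $Z$ or are both null-homotopic in $Z$. This holds before and after the collapse, so the two classes stay distinct.

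The collapsed surface, with its graph and loops, has one of finitely many topological types for given $L$. By a theorem of Paris \cite[Theorem~1.7]{Par}, distinct conjugacy classes in a closed oriented surface group remain distinct in some finite $3$--group quotient. Apply this to each type.
\end{proof}

\begin{lemma}\label{Lem:Generic}
Given $L$ and $\epsilon>0$ there is $n$ with the following property. For every finite list of non-trivial elements of $\Pi$, each of complexity at most $L$, some homomorphism to a $3$--group of order at most $n$ kills at most a fraction $\epsilon$ of the list.
\end{lemma}

\begin{proof}
Let $k$ be as in Lemma~\ref{Lem:Separate} and let $r=3^k$. Every $3$--group of order at most $r$ embeds in the group $U$ of $r\times r$ unitriangular matrices over $\F_3$. So for $\gamma$ in the list there is $\rho_0\colon\Pi\to U$ with $\rho_0(\gamma)\neq1$.

Regard the entries of the images of the standard generators of $\Pi$ as variables, say $m$ of them. The surface relation and the condition $\rho(\gamma)=\rho_0(\gamma)$ form a system of at most $r^2$ polynomial equations of degree less than $r$. Warning's second theorem \cite{War} says that a solvable system over $\F_3$ in $m$ variables, with degrees summing to $D$, has at least $3^{m-D}$ solutions. Hence a uniformly random homomorphism $\Pi\to U$ is non-trivial on $\gamma$ with probability at least $3^{-r^3}$. Take the product of sufficiently many independent ones, and compute the expected fraction killed.
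\end{proof}

\subsection*{Curves without large grids}

\begin{lemma}\label{Lem:Polygon}
Let $c,d$ be simple closed geodesics with no $K$--grid. Let $P\subset\HH$ be a convex polygon with at most $m$ sides, lying alternately on lifts of $c$ and of $d$. Then some side of $P$ has at most $mK$ crossing points of lifts of $c$ and $d$ in its interior.
\end{lemma}

\begin{proof}
Suppose not. A lift entering $P$ through one side leaves through another side of the same type. So every side is joined to some other side by a \emph{bundle} of $K$ lifts. Choose a bundle that cuts off as few sides as possible, and a side of the other type among those cut off. By minimality, a bundle starting on this side must cross the first bundle. The two bundles form a $K$--grid.
\end{proof}

\begin{proposition}\label{Prop:Rigid}
Given $K$ there is $k$ such that, if $c,d$ are simple closed geodesics with no $K$--grid, then
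\[
i(\psi c,d)\geq\tfrac12\,i(c,d)\qquad\text{for all }\psi\in G_k .
\]
\end{proposition}

\begin{proof}
Let $B=i(c,d)$, which we may assume is positive. In this proof ``bounded'' means bounded in terms of $K$. By Lemma~\ref{Lem:Deep} we may take $k$ so large that a single lift $\Phi$ of $\psi$ acts on all the $3$--covers of bounded degree used below, trivially on their homology with $\F_3$ coefficients. We denote all of these actions by $\psi$.

\emph{Step 1: a cover with few disk regions.} We find a regular $3$--cover $S_1$ of bounded degree $n_1$ such that
\begin{equation}\label{Eq:Disks}
\sum D(c_1,d_1)\leq n_1B/16 .
\end{equation}
The sum is over pairs of elevations of $c$ and $d$, and $D(c_1,d_1)$ is the number of disk components of $S_1-(c_1\cup d_1)$.

These disks have at most $4n_1B$ corners in total, so at most $n_1B/32$ of them have more than $128$ corners. By Lemma~\ref{Lem:Polygon}, each of the others has a side that is a \emph{short arc}. By this we mean an arc of a lift of $c$ or $d$ that joins two crossing points and has at most $128K$ crossing points in its interior. Modulo $\Pi$ there are at most $2B(128K+1)$ short arcs.

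Consider a short arc on a lift of $c$, with ends on lifts $\tilde d$ and $\gamma\tilde d$, and let $\delta$ generate the stabilizer of $\tilde d$. We may choose $\gamma$ to be represented by the arc followed by a subarc of $d$. Then $[\gamma,\delta]$ is non-trivial and has bounded complexity. If $\tilde d$ and $\gamma\tilde d$ project to the same elevation in a regular cover, then $[\gamma,\delta]$ dies in the deck group. Treat short arcs on $d$ in the same way.

By Lemma~\ref{Lem:Generic}, we can choose $S_1$ so that at most $B/64$ of these commutators die. Each corresponding arc has $n_1$ lifts to $S_1$. Each lift determines a pair $(c_1,d_1)$ and is a side of at most two of its disks. This proves \eqref{Eq:Disks}.

\emph{Step 2: a cover with few regions.} Fix a pair $(c_1,d_1)$ with $B_1\geq1$ crossings and $D_1$ complementary disks. There are at most $B_1+2\leq3B_1$ complementary regions. Each region that is not a disk contains an essential simple closed curve $a$.

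Apply Lemma~\ref{Lem:Generic} on $S_1$ to the elements $a^{27}$, with $\epsilon=1/200$. We obtain a regular $3$--cover $S_2\to S_1$ of bounded degree $n_2$. When $a^{27}$ survives in the deck group, the preimage of its region has at most $n_2/81$ components. So the number $r$ of complementary regions of the preimage of $c_1\cup d_1$ satisfies
\begin{equation}\label{Eq:Regions}
r\leq n_2\bigl(D_1+3B_1(\tfrac1{81}+\tfrac1{200})\bigr)\leq n_2(D_1+B_1/16).
\end{equation}

\emph{Step 3: a bilinear form.} Fix elevations $c_2,d_2$ of $c_1,d_1$ to $S_2$ and orient them. Let $X=c_2\cap d_2$, and let $\operatorname{sgn}(x)$ be the sign of $x\in X$. Put $E=H_1(S_2;\F_3)/\langle c_2,d_2\rangle$, and choose lifts $\hat c,\hat d$ to the cover with deck group $E$. Define $e(x)\in E$ by requiring that $\hat c$ meet $e(x)\hat d$ over $x$. For affine functions $v,v'\colon E\to\F_3$, set
\[
\langle v,v'\rangle=\sum_{x\in X}\operatorname{sgn}(x)\,v(e(x))\,v'(e(x)).
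\]

The linear parts of $v$ and $v'$ define a cover of $S_2$ of degree at most $9$. Group the terms of the sum by the value of $(v(e(x)),v'(e(x)))$. This expresses $\langle v,v'\rangle$ through algebraic intersection numbers, in that cover, of the image of $\hat c$ with the translates of the image of $\hat d$. Modulo $3$, these numbers do not change when $\hat c$ is replaced by $\psi\hat c$. So the same form is given by a sum over the crossings of $\psi c_2$ with $d_2$, and its rank is at most $i(\psi c_2,d_2)$.

Let $J\subseteq\F_3^X$ be the annihilator of the functions $v\circ e$. Our form comes from restricting a non-degenerate form on $\F_3^X$ to a subspace of codimension $\dim J$. Hence
\begin{equation}\label{Eq:Rank}
i(\psi c_2,d_2)\geq|X|-2\dim J .
\end{equation}

An element $(m_x)\in J$ satisfies $\sum m_x=0$ and $\sum m_xe(x)=0$. The first equation gives a cycle in $c_2\cup d_2$ whose part in $c_2$ has boundary $\sum m_xx$. By the second, this cycle is null-homologous after adding multiples of $c_2$ and $d_2$. The sets $X$ for different pairs $(c_2,d_2)$ are disjoint, and the null-homologous cycles in the preimage of $c_1\cup d_1$ form a space of dimension $r-1$. So the sum of $\dim J$ over all pairs is less than $r$.

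Now sum \eqref{Eq:Rank} over $(c_2,d_2)$ and use \eqref{Eq:Regions} to get $i(\psi c_1,d_1)\geq\frac78B_1-2D_1$. Summing over $(c_1,d_1)$ and using \eqref{Eq:Disks} gives $i(\psi c,d)\geq\frac34B$.
\end{proof}

\section{Horseshoes of bounded period}\label{Sec:Horseshoe}

In Sections~\ref{Sec:Horseshoe}--\ref{Sec:Flip}, $f\in G$ is pseudo-Anosov on an invariant subsurface $Y$. Give the interior of $Y$ its singular flat metric, with the boundary components regarded as punctures \cite{FLP}. Then $f$ acts affinely, dividing horizontal lengths by some $\lambda>1$ and multiplying vertical lengths by $\lambda$. There are no closed horizontal or vertical leaves, and no essential non-peripheral free homotopy class in $Y$ is periodic under $f$.

Fix a component $\widetilde Y$ of the preimage of $Y$ in $\HH$. Lifts of powers of $f$ will always preserve $\widetilde Y$.

\subsection*{Flat staircases}

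All segments are assumed to avoid the singular points. A \emph{rectangle} is a Euclidean rectangle in $\widetilde Y$ with horizontal and vertical sides and no singular points. We define staircases in the flat metric as before, and write $(s,t)$ for one with horizontal side $s$ and vertical side $t$. Its \emph{area} is $|s||t|$.

A staircase is transverse to a diagonal measured foliation. So it is essential and non-peripheral, and its lifts are embedded lines. It also realizes its intersection number $|s|$ with the vertical foliation.

Let $A$ be the infimum of the areas of staircases. Applying a power of $f$ makes the two sides of a staircase comparable in length, and sufficiently short loops are trivial or peripheral. So $A>0$. We will use two observations.
\begin{enumerate}[label=(S\arabic*)]
\item If $s$ is horizontal, $t$ is vertical and $|s||t|<A$, then $s\cap t$ has at most two points.
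\item If a rectangle contains points $q\neq\gamma q$ with $\gamma\in\Pi$, then $\gamma$ is represented by a staircase whose sides lift into the rectangle. In particular, rectangles of area less than $A$ embed in $Y$.
\end{enumerate}
For (S2), note that in flat coordinates $\gamma$ is a translation or a half-turn. A half-turn would fix the midpoint of $q$ and $\gamma q$. The translation is neither horizontal nor vertical, so an L--shaped path from $q$ to $\gamma q$ projects to a staircase.

A \emph{$K$--grid} for a horizontal segment $s$ and a vertical segment $t$ consists of $K$ lifts of $s$ and $K$ lifts of $t$, with each of the former crossing each of the latter. By Gauss--Bonnet, the outermost four bound a rectangle.

\begin{lemma}\label{Lem:FlatRigid}
Given $K\geq3$ there is $k$ with the following property. Let $c=(s,v)$ and $d=(h,t)$ be reduced staircases in general position. Suppose that $|v\cap h|\leq2$ and that $s,t$ have no $K$--grid. Then $i(\psi c,d)\geq\frac12i(c,d)$ for all $\psi\in G_k$.
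\end{lemma}

\begin{proof}
If $c$ has a self-crossing, this divides it into loops $\gamma,\gamma'$, each of which turns the same way at both corners. The horizontal side of either loop can be shortened by pushing its vertical side. So their intersection numbers with the vertical foliation add up to less than $|s|$. It follows that $\gamma$ and $\gamma'$ do not lie in a cyclic group, and so $[\gamma,\gamma']\neq1$. In a regular cover where this commutator survives, the elevations of $c$ are embedded. By Lemma~\ref{Lem:Separate}, there is a $3$--cover of universally bounded degree $n$ in which all elevations of $c$ and $d$ are embedded. Each has at most $2n$ corners.

Let $c',d'$ be elevations, and suppose their geodesic representatives have an $mK$--grid, where $m=4nK+1$. Removing bigons deletes crossing points of $c'$ and $d'$ without changing the order of the rest. So the same pattern of crossings occurs among lifts of $c'$ and $d'$. By Lemma~\ref{Lem:Grid}, the relevant part of each lift has at most $2n$ corners.

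Divide the grid into $m^2$ blocks of size $K\times K$. There are at most $4nmK<m^2$ corners in all, so some block contains none. This block is a $K$--grid for $s,t$ or for $h,v$, contrary to hypothesis.

Now apply Lemma~\ref{Lem:Deep}(2) and Proposition~\ref{Prop:Rigid} to each pair $(c',d')$, and sum.
\end{proof}

\subsection*{Two fixed points in one rectangle}

\begin{proposition}\label{Prop:Horseshoe}
There is a universal $M$ such that $\mu=\lambda^M>2$, and some rectangle of area less than $2\mu A$ contains fixed points of two distinct lifts of $f^{2M}$.
\end{proposition}

\begin{proof}
Let $M=3^k$ and $g=f^M\in G_k$. Here $k$ is large enough for Lemma~\ref{Lem:FlatRigid} with $K=200$, and large enough that Lemma~\ref{Lem:Separate} gives
\begin{equation}\label{Eq:Five}
i(b,gb)\geq5\quad\text{and}\quad i(b,g^2b)\geq5\qquad\text{for every reduced staircase }b .
\end{equation}

\emph{A minimal grid.} Choose a reduced staircase $b_0=(s_0,t_0)$ of area less than $\min(2,\lambda)A$, with sides on non-periodic leaves. By (S1), $|gs_0\cap t_0|\leq2$. Put $t=gt_0$. If $s_0,t$ had no $200$--grid, then Lemma~\ref{Lem:FlatRigid} would give
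\[
2\geq i(gb_0,gb_0)\geq\tfrac12\,i(b_0,gb_0),
\]
contradicting \eqref{Eq:Five}. So they have one.

The set $g^2s_0\cap t$ has at most two points. Cut $s_0$ at their preimages under $g^2$, into at most three pieces. Divide the columns of the grid into three consecutive groups of at least $66$. Each row crosses one entire group within a lift of one piece. By the pigeonhole principle, there is a segment $s\subseteq s_0$ such that
\begin{equation}\label{Eq:Empty}
g^2s\cap t=\emptyset
\end{equation}
and $s,t$ have a $20$--grid. Take $s$ minimal with this property. Then $s,t$ have no $22$--grid.

Let $R$ be the rectangle spanned by a $20$--grid, with width $w$ and height $w'$. Then $w\leq|s_0|$ and $w'\leq\mu|t_0|$, so $R$ has area less than $2\mu A$. By (S1), a horizontal segment meeting three columns has length at least $A/|t|>w/2\mu$. Likewise a vertical segment meeting three rows has length greater than $w'/2\mu$. Since there are twenty columns, $\mu>2$.

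Let $R^\circ$ be the open rectangle bounded by the third and eighteenth rows and columns. Suppose that a lift $\Psi$ of $g^2$ takes a point $q\in R^\circ$ into $R^\circ$. The points within height $w'/\mu^2$ of $q$ form a full horizontal strip of $R$. Its image has width $w/\mu^2$ and crosses $R$ from bottom to top. So $\Psi$ has a fixed point in $R$. It therefore suffices to find two such lifts.

\emph{Case 1: $R^\circ$ does not embed in $Y$.} By (S2) there is a reduced staircase $b=(h,v)$ whose sides lift into $R^\circ$, and we may put these sides on non-periodic leaves. Since $|g^2h||v|<2A/\mu<A$, we have $|g^2h\cap v|\leq2$. By \eqref{Eq:Five}, $g^2v\cap h$ has at least three points. These give distinct lifts $\Psi$.

\emph{Case 2: $R^\circ$ embeds in $Y$.} Choose three segments in $R^\circ$, on generic leaves. The horizontal segment $h$ lies between rows $17$ and $18$ and crosses columns $4,5,6$. The vertical segments $v_1,v_2$ lie between columns $17$ and $18$, and cross rows $4,5,6$ and rows $8,9,10$ respectively. We take them short enough that $h$ misses $v_1\cup v_2$, and no horizontal segment of $R$ meets both $v_1$ and $v_2$. There are reduced staircases $d\subseteq h\cup t$ and $c_j\subseteq s\cup v_j$.

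Since $R^\circ$ embeds, $c_j$ crosses it from left to right and $d$ crosses it from bottom to top. So they meet. At every point of $c_j\cap d$, the curve $c_j$ is horizontal and $d$ is vertical. A bigon between lifts would thus have two convex right angles at these crossings, and its other corners would cancel in pairs. Its total turning would be $\pi$, whereas Gauss--Bonnet requires at least $2\pi$. So there are no bigons, and $i(c_j,d)>0$.

By Lemma~\ref{Lem:FlatRigid}, $g^2c_j$ meets $d$. In view of \eqref{Eq:Empty}, $g^2v_j$ meets $h$. This gives lifts $\Psi_j$ with $\Psi_jv_j\cap h\neq\emptyset$. They are distinct, because no horizontal leaf of $\widetilde Y$ meets both $v_1$ and $v_2$.
\end{proof}

\subsection*{The horseshoe}

Let $F_0,F_1$ be the squares of the two lifts. Their fixed points lie on non-singular leaves, and they share no leaf, since a non-trivial element of $\Pi$ preserves none. Let $Q$ be the rectangle having these points as opposite corners. Rescale and reflect the coordinates so that $Q=[0,1]^2$ and $F_i$ fixes $(i,i)$. With $\Lambda=\mu^4$, the map $F_i$ is given on a horizontal strip of $Q$ by
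\[
F_i(x,y)=\bigl(i+(x-i)/\Lambda,\ i+\Lambda(y-i)\bigr).
\]
Every positive word in $F_0,F_1$ therefore has a fixed point in $Q$. Put
\[
F_*=F_0F_1F_1F_0,\qquad F=F_*^8,\qquad R_j=F^jQ,
\]
\[
\gamma_j=F^jF_0^{32}F^{-j-1},\qquad \gamma_j'=F^jF_1^{32}F^{-j-1}.
\]
Then $F$ is a lift of $f^N$, where $N=128M$ is universal, and $\gamma_j,\gamma_j'\in\Pi$.

The leaves containing the sides of $R_j$ straighten to four geodesics in $\HH$. Let $V_j$ be the set of geodesics running between the two vertical ones, that is, having one endpoint in each of the two closed arcs of $\partial\HH$ that join them. Define $H_j$ similarly, using the horizontal ones. Every geodesic in $H_j$ crosses every geodesic in $V_j$. Recall that a lamination is \emph{maximal} if its complementary regions are ideal triangles.

\begin{lemma}\label{Lem:Boxes}
The following hold for every $j$.
\begin{enumerate}[label=\textup{(\arabic*)}]
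\item The sets $\gamma_jV_{j+1}$, $V_{j+1}$, $\gamma_j'V_{j+1}$ lie in $V_j$, side by side in this order, with disjoint arcs of endpoints. The same holds for $\gamma_j^{-1}H_j$, $H_j$, $\gamma_j'^{-1}H_j$ in $H_{j+1}$.
\item The elements $\gamma_0,\gamma_1$ do not commute, and no pair of pants in $S$ carries five of the $\gamma_i$.
\item The geodesic quadrilateral corresponding to $R_j\cap R_{j+1}$ embeds in $S$.
\item Every maximal lamination has a leaf in $V_j$ or a leaf in $H_{j+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $j=0$. The rectangles $F_0^{32}Q$, $FQ$, $F_1^{32}Q$ cross $Q$ in disjoint vertical strips, in this order. The images of $Q$ under the inverse maps cross it in disjoint horizontal strips. This is (1).

The element $\gamma_0$ translates a point of $Q$ to another point of $Q$, so it is non-peripheral by (S2). If it commuted with $\gamma_1=F\gamma_0F^{-1}$, then $F$ would normalize the maximal cyclic subgroup containing it, and its class would be periodic. Next, a loop in a pair of pants fills one of only four subsurfaces, and none of these is $Y$. The subsurfaces filled by the $\gamma_i$ are the images of one another under powers of $f^N$, so they are all distinct unless they equal $Y$. This proves (2).

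The rectangle $R_0\cap R_1$ has area less than $2\mu^{-127}A<A$, so it embeds by (S2). If two translates of the geodesic quadrilateral met, they would share a crossing point of two of their sides, and the corresponding flat rectangles would meet. This proves (3).

For (4), we first claim that the leaves through the horizontal sides of $R_1$ do not cross those through the vertical sides of $R_0$. The fixed point $p$ of $F_*$ has distance at least $\Lambda^{-2}$ from each side of $Q$. A crossing would give a rectangle with a corner at $p$, of width at least $\Lambda^{-2}$ and height at least $\Lambda^{30}$. Applying $F_*^{-4}$, we get a square of side $\Lambda^{14}$ with a corner at $p$.

The fixed points of $F_0^4$, $F_0^2F_1^2$, $F_1^2F_0^2$, $F_1^4$ lie in the four open quadrants at $p$. Let $F'$ be the one of these words whose fixed point lies in the square. Take coordinates in which the square is $[0,\Lambda^{14}]^2$ and $p=0$. On $[\Lambda^4,\Lambda^9]^2$, the elements $F'^{-1}F_*$ and $F'F_*^{-1}$ of $\Pi$ act as non-zero translations, by at most $\Lambda^4$ in each coordinate. So their commutator fixes a point and is trivial. But $F_*$ conjugates the first to the inverse of the second, and they are non-peripheral by (S2). This is impossible, as in the proof of (2), and the claim follows.

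By the claim, the two arcs defining $V_0$ and the two arcs defining $H_1$ cover $\partial\HH$, with four open overlaps. Let $z$ be a maximal lamination. In each overlap choose a point that is not an endpoint of a leaf of $z$; an endpoint of a lift of a non-simple closed geodesic will do. A leaf separating two of these points from the other two lies in $V_0$ or $H_1$. If there were no such leaf, each point would be cut off from the other three by an outermost leaf. These four leaves would bound a common complementary region, contradicting maximality.
\end{proof}

\section{Walls in the set of maximal laminations}\label{Sec:Lam}

Let $\cZ$ be the set of maximal geodesic laminations on $S$, with its action of $G$. Define
\[
W^-=\{z: z\text{ has a leaf in }H_{-7}\},\qquad W^+=\{z: z\text{ has a leaf in }V_7\}.
\]
These sets are disjoint, since two such leaves would cross. Let $T=f^{15N}$, and let $o\in\cZ$ contain a pants decomposition. We now verify (W1)--(W3).

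\begin{lemma}\label{Lem:NonTransverse}
No two $G$--translates of $W$ are transverse.
\end{lemma}

\begin{proof}
Let $x,y\in W^-$ and $z,w\in W^+$. Say that crossing leaves $\beta\subset y$ and $\kappa\subset z$ are \emph{framed} if there is a leaf of $x$ on each side of $\beta$, and a leaf of $w$ on each side of $\kappa$, such that $\beta$ and its two neighbors all cross $\kappa$ and its two neighbors. By Lemma~\ref{Lem:Boxes}(1), this holds if $\beta\in H_{j-1}$ and $\kappa\in V_{j+1}$ for some $|j|\leq6$.

Choose leaves $\beta_0\in H_{-7}$ of $y$ and $\kappa_0\in V_7$ of $z$. Let $\sigma$ be the segment of $\beta_0$ between $\gamma_{-2}\kappa_0$ and $\gamma_{-2}'\kappa_0$. Let $\tau$ be the segment of $\kappa_0$ between $\gamma_2^{-1}\beta_0$ and $\gamma_2'^{-1}\beta_0$. Let $\Theta$ be the image of $\sigma\cup\tau$ in $S$. The segments $\tau,\gamma_0\tau,\gamma_1\tau$ all cross $\sigma$, so $\Theta$ carries $\langle\gamma_0,\gamma_1\rangle$. Leaves of $z$ crossing $\sigma$ lie in $V_{-2}$, and leaves of $y$ crossing $\tau$ lie in $H_3$. So every crossing of $y$ with $z$ on $\Theta$ is framed.

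Suppose $W$ and $uW$ are transverse. Then we may choose the four laminations so that also $x,z\in uW^-$ and $y,w\in uW^+$. The same construction for $uW$ gives a graph $\Theta'\subseteq y\cup z$ carrying $u\langle\gamma_0,\gamma_1\rangle$. Its crossings are framed with the roles of $y$ and $z$ exchanged. By Lemma~\ref{Lem:Displace}, $\Theta$ meets $\Theta'$. All of their segments end at crossings of $y$ with $z$, so the two graphs share such a crossing. Thus some pair $\beta,\kappa$ is framed in both ways.

Order the arc of $\partial\HH$ from an endpoint of $\beta$ to an adjacent endpoint of $\kappa$. The first framing gives a leaf of $x$ beside $\beta$ and a leaf of $w$ beside $\kappa$, with endpoints $x_1,w_1$ in this arc. These leaves cross, so $x_1<w_1$. The second framing gives a leaf of $w$ beside $\beta$ and a leaf of $x$ beside $\kappa$, with endpoints $w_2<x_2$. The two leaves of $x$ do not cross, so $x_2\leq x_1$. Similarly $w_1\leq w_2$. Hence $x_1<w_1\leq w_2<x_2\leq x_1$, a contradiction.
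\end{proof}

\begin{lemma}\label{Lem:Finite}
Conditions \textup{(W2)} and \textup{(W3)} hold.
\end{lemma}

\begin{proof}
We have $W<TW$ by Lemma~\ref{Lem:Boxes}(4).

We claim that if $z\in W^+$ contains a pants decomposition $\cP$, then $\cP$ has a lift in $V_1$. Let $\kappa\in V_7$ be a leaf of $z$. Let $\sigma$ be the segment between $\gamma_1\kappa$ and $\gamma_1'\kappa$ of any geodesic in $H_1$. It crosses $\kappa$ and $\gamma_2\kappa,\dots,\gamma_6\kappa$. If no lift of $\cP$ met $\sigma$, then $\sigma\cup\kappa$ would project into one pair of pants, contradicting Lemma~\ref{Lem:Boxes}(2). A lift of $\cP$ meeting $\sigma$ is a leaf of $z$, so it lies in $V_1$. This proves the claim. Symmetrically, if $z\in W^-$ then $\cP$ has a lift in $H_{-1}$.

Suppose $o$ had a leaf in every $V_j$. By the claim, its pants decomposition would have a lift in each of the disjoint sets $\gamma_jV_{j+1}$, for $j\geq0$. This is impossible, because they all lie in the compact set $V_0$. Likewise $o$ does not have a leaf in every $H_j$. With Lemma~\ref{Lem:Boxes}(4), this gives (W2). It also shows that some translate of $o$ has a leaf in $V_0$ and none in $V_1$. So $W^-\cup W^+\neq\cZ$.

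Now let $x,y\in Go$, with pants decompositions $\cP_x,\cP_y$, and let $U\in[x,y]$. By the claim and Lemma~\ref{Lem:Boxes}(1), there is a $2$--grid for $(\cP_x,\cP_y)$ with the following property. Every lamination in $U^-$ has a leaf separating its two lifts of $\cP_x$, and every lamination in $U^+$ has a leaf separating its two lifts of $\cP_y$. No lamination has leaves of both kinds.

If $U_1<U_2<U_3$, then a lamination on neither side of $U_2$ lies in $U_1^+\cap U_3^-$. So $U_1$ and $U_3$ have different grids modulo $\Pi$. Now (W3) follows from Lemma~\ref{Lem:Grid}.
\end{proof}

\section{Reversing a wall}\label{Sec:Flip}

We keep the wall $W$ of the previous section. Our goal is the following.

\begin{proposition}\label{Prop:NoFlip}
There is a universal $k$ such that no $\psi\in G_k$ and $z\in\cZ$ satisfy $z,\psi^2z\in W^-$ and $\psi z,\psi^3z\in W^+$.
\end{proposition}

We will twice use the same contradiction. By Lemmas~\ref{Lem:Hand} and~\ref{Lem:Separate}, there is a universal $k$ for which the following is impossible when $\psi\in G_k$:
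\begin{itemize}
\item[($*$)] two classes $b$ and $\psi b$ are represented by staircases of opposite handedness for the same ordered pair of laminations, and their four sides cross in at most $12$ points altogether.
\end{itemize}
Fix this $k$, an element $\psi\in G_k$ and a lamination $z$. Write $z_i=\psi^iz$.

Suppose $D\subset S$ is an embedded convex geodesic quadrilateral with two opposite sides on leaves of $z_1$, and that arcs $\sigma\subset z_0$ and $\sigma'\subset z_2$ join these sides inside $D$. Each component of $z_1\cap D$ crosses $\sigma$ and $\sigma'$ once. Moving along these components gives an order-preserving bijection $\sigma\cap z_1\to\sigma'\cap z_1$, which we call \emph{sliding}. It takes a staircase for $(z_0,z_1)$ with a side in $\sigma$ to a staircase for $(z_2,z_1)$ with a side in $\sigma'$. The two staircases are homotopic, and they have the same handedness and the same number of self-crossings.

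\begin{lemma}\label{Lem:Slide}
In this situation, $|\sigma'\cap\psi\sigma|\leq2$ and $|\sigma\cap\psi\sigma|\leq4$.
\end{lemma}

\begin{proof}
Each point of $\sigma'\cap\psi\sigma$ is obtained by sliding a point $p\in\sigma\cap z_1$, and is also the image under $\psi$ of a point $q\in\sigma\cap z_1$. A point of $\sigma$ occurs in at most two of these pairs $(p,q)$. Suppose there are at least three pairs, and let $\sigma_1\subseteq\sigma$ be a minimal arc containing at least three of them. It contains at most four. So if $\sigma_1'\subseteq\sigma'$ is the corresponding arc, then $\sigma_1'\cap\psi\sigma_1$ has three or four points.

Hence $\sigma_1'\cup\psi\sigma_1$ contains a staircase $b'$ for $(z_2,z_1)$. Slide it back to a staircase $b$ for $(z_0,z_1)$. One side of $b$ lies in $\sigma_1$, and the other meets $\sigma_1$ at most four times. So $\psi b$ is a staircase for $(z_1,z_2)$ with one side in $\psi\sigma_1$, and its other side meets $\psi\sigma_1$ at most four times. As staircases for $(z_1,z_2)$, the curves $b'$ and $\psi b$ have opposite handedness. This is ($*$), which proves the first inequality.

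The arc $\psi\sigma\subset z_1$ contains every component of $z_1\cap D$ that it meets, with at most one exception at each end. The second inequality follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:NoFlip}]
Suppose there are leaves $\beta\subset z_0$ and $\beta'\subset z_2$ in $H_{-7}$, and leaves $\kappa\subset z_1$ and $\kappa'\subset z_3$ in $V_7$.

Let $D$ be the part of the geodesic quadrilateral for $R_{-3}\cap R_{-2}$ lying between $\gamma_{-2}\kappa$ and $\gamma_{-2}'\kappa$. Let $\sigma,\sigma'$ be the arcs of $\beta,\beta'$ in $D$. Let $D'$ be the part of the quadrilateral for $R_3\cap R_4$ lying between $\gamma_2^{-1}\beta'$ and $\gamma_2'^{-1}\beta'$. Let $\tau,\tau'$ be the arcs of $\kappa,\kappa'$ in $D'$. Both $D$ and $D'$ embed in $S$, by Lemma~\ref{Lem:Boxes}(3). Applying Lemma~\ref{Lem:Slide} to $z_0$ and to $z_1$, we obtain
\[
|\sigma'\cap\psi\sigma|\leq2,\qquad|\tau\cap\psi\tau|\leq4 .
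\]

The leaf $\beta$ crosses $\kappa$ and $\gamma_0\kappa$ with the same sign, because $F_0$ and $F_1$ preserve the coordinate directions. These crossings are the corners of a staircase in $\sigma\cup\tau$. Let $b$ be a reduced staircase contained in it, and slide $b$ to a staircase $b'$ with a side in $\sigma'$.

The $z_1$--sides of $b$ and $b'$ lift to segments of $\kappa$ bounded by geodesics in $H_1$, and these geodesics separate the two leaves bounding $\tau$. Therefore $b'\subseteq\sigma'\cup\tau$ and $\psi b\subseteq\psi\sigma\cup\psi\tau$. The sides of each curve cross at most three times, and the two curves cross each other at most six times. As staircases for $(z_1,z_2)$ they have opposite handedness. This is ($*$).
\end{proof}

\section{Proof of the main theorems}\label{Sec:Last}

We first prove a more precise form of Theorem~\ref{Thm:Level}.

\begin{theorem}\label{Thm:Precise}
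There is a universal $\varepsilon>0$ with the following property. If $f\in G$ is not a multitwist, then $G$ has a homogeneous quasimorphism $\varphi$ of defect at most $18$ with $\varphi(f)\geq36\varepsilon$. Hence $\scl_G(f)\geq\varepsilon$.
\end{theorem}

\begin{proof}
The element $f$ is pseudo-Anosov on some subsurface. So Section~\ref{Sec:Lam} provides a wall $W$ satisfying (W1)--(W3), with $T=f^{15N}$. Let $k$ be as in Proposition~\ref{Prop:NoFlip}, and put $n=3^k$ and $L=300n$. For every $v\in G$ we have $v^n\in G_k$. Since $n$ is odd, Lemma~\ref{Lem:Reflect} and Proposition~\ref{Prop:NoFlip} show that there is no $L$--fold. Proposition~\ref{Prop:QM} now gives $\varphi$ with
\[
\varphi(f)\geq\frac1{15N(L+1)},
\]
and both $N$ and $L$ are universal.
\end{proof}

For multitwists we use annular projections, as in \cite{BBF2}. Let $x,y$ be simple closed curves crossing a simple closed curve $a$. Let $\tw_a(x,y)$ be their signed relative twisting about $a$, namely the largest algebraic intersection number of lifts of $x$ and $y$ that cross the annular cover. It is invariant under $\Mod(S)$. With a suitable sign convention, there is a universal integer $C\geq1$ for which the following hold.
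\begin{enumerate}[label=(A\arabic*)]
\item $|\tw_a(x,y)+\tw_a(y,z)-\tw_a(x,z)|\leq C$.
\item If $a$ occurs in a multitwist $f$ with exponent $e$, then $|\tw_a(x,f^nx)-ne|\leq C$ for all $n$.
\item If $a,a',x$ pairwise cross, then $|\tw_a(x,a')|\leq C$ or $|\tw_{a'}(x,a)|\leq C$.
\item For fixed $x,y$, only finitely many $a$ have $|\tw_a(x,y)|>C$.
\end{enumerate}
For (A1) and (A2) see \cite[\S2.4]{MM}. Statement (A3) is Behrstock's inequality \cite{Beh}, with a universal constant due to Leininger \cite{Man}. For (A4) see \cite{BBF1}.

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Since $\I(S)\leq G$, Theorem~\ref{Thm:Precise} reduces us to a non-trivial multitwist $f\in\I(S)$. The Johnson homomorphism maps $\I(S)$ to a free abelian group, so $\scl(f)=\infty$ unless $f$ lies in its kernel. A multitwist lies in this kernel only if all of its curves are separating \cite[Appendix~A]{BBM}. After inverting $f$ if necessary, we may thus assume that a separating curve $c$ occurs in $f$ with exponent $e>0$.

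All curves in the $\I(S)$--orbit of $c$ induce the same splitting of $H_1(S;\Z)$, so any two distinct ones cross. Let $o$ be a simple closed curve whose class lies in neither summand. Every curve in $\cZ=\I(S)o$ crosses every curve in the orbit of $c$. Put
\[
W^\pm=\{x\in\cZ:\pm\tw_c(o,x)\geq10C\},\qquad T=f^{30C}.
\]
Condition (W2) follows from (A1) and (A2). Call $uc$ the \emph{core} of the wall $uW$. By (A1),
\begin{equation}\label{Eq:Twist}
\tw_{uc}(x,y)\geq19C\qquad\text{for }x\in uW^-,\ y\in uW^+ .
\end{equation}

By \eqref{Eq:Twist} and (A1), walls with the same core are not transverse. Suppose two walls have cores $a\neq a'$. Then $|\tw_a(x,a')|>C$ throughout one side of the first, and $|\tw_{a'}(x,a)|>C$ throughout one side of the second. These sides are disjoint by (A3). So (W1) holds.

By (A4), the walls of $[x,y]$ have finitely many cores. If $uW<u'W$ have the same core $a$, then $u'o\in uW^+$, so $\tw_a(x,u'o)\geq\tw_a(x,uo)+9C$. For walls of $[x,y]$ these numbers lie between $0$ and $\tw_a(x,y)$. Reversed walls are handled by exchanging $x$ and $y$. So (W3) holds.

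Finally, suppose $u$ is a $0$--fold, and let $a=uc$. Then $u\overline W\in[f^{-n}o,f^no]$ for all large $n$, so $\tw_a(f^no,f^{-n}o)\geq19C$. If $a=c$, this contradicts (A2). If $a\neq c$, then $|\tw_c(f^{\pm n}o,a)|>C$ for large $n$. So $|\tw_a(f^{\pm n}o,c)|\leq C$ by (A3), and this contradicts (A1).

Proposition~\ref{Prop:QM}, with $L=0$, now gives $\scl_{\I(S)}(f)\geq1/(1080\,C)$.
\end{proof}

\end{document}
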